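# The Complexity of Detecting Patterns That Have No Orientation of Small Outdegree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the detection of patterns of large degeneracy, that is, patterns all of whose acyclic orientations have large outdegree. We show that it is hard even to tell $N$-vertex hosts that contain *every* $h$-vertex pattern from hosts that contain *no* $h$-vertex pattern of degeneracy above $d$, however large $h$ is compared with $d$. For colourful copies, the Exponential Time Hypothesis (ETH) implies that this takes time $N^{\Omega(d)}$, which is optimal. For uncoloured copies, Gap-ETH implies that it takes time $N^{\Omega(d^{1/3})}$.

Consequently, under Gap-ETH, subgraph isomorphism is not fixed-parameter tractable for any pattern class of unbounded degeneracy, and Densest $k$-Subgraph has no fixed-parameter $o(k)$-approximation. Under ETH alone, Clique and binary constraint satisfaction with $k$ variables have no fixed-parameter $o(k)$-approximation. The proofs use tensor products of algebraic-geometry codes, a percolation lemma that gives an agreement test on every graph of large minimum degree, and a first-moment argument for random partial assignments.

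## 1 Introduction

Given a small pattern $H$ and a large host $G$, we may ask how many copies of $H$ there are in $G$, or only whether there is one. For counting, complete classifications are available. Bressan, Lanzinger and Roth [5] obtained one for digraphs with the outdegree of the host as an additional parameter. Their hardness proofs write subgraph counts as linear combinations of homomorphism counts and isolate a hard term by interpolation.

Interpolation needs exact values, so it says nothing about detection. For a class $C$ of graphs, the detection problem is the following.

> $\mathrm{Sub}(C)$
> **Input:** graphs $H\in C$ and $G$
> **Output:** whether $G$ has a subgraph isomorphic to $H$
> **Parameter:** $|H|$

This problem is in FPT when $C$ has bounded treewidth [1], and Grohe [15] conjectured hardness otherwise. The difficulty is that a reduction must exclude every copy of $H$ from its negative instances, including copies that ignore the intended structure. Even the class of complete bipartite graphs resisted for years, until Lin [20] proved it hard.

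Our aim is a reduction that needs to know nothing about the pattern except its size and density. The measure of density is the one underlying [5]. The *degeneracy* of a graph is the least $d$ for which it has an acyclic orientation of maximum outdegree at most $d$. We construct hosts that either contain a huge clique, or else have such an orientation on each of their small subgraphs.

Section 2 states the results, and Section 3 explains the ideas and discusses earlier work. Sections 4–7 contain the proofs.

## 2 Results

Throughout, $N$ is the number of vertices of the host. A subgraph of a vertex-coloured graph is *colourful* if its vertices have distinct colours. For integers $h\ge d+2$ we consider two promise problems.

> $\mathrm{ColGap}(h,d)$
> **Input:** a graph $G$, properly coloured with $h$ colours
> **Yes:** $G$ contains $K_h$
> **No:** every colourful subgraph of $G$ has degeneracy at most $d$

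> $\mathrm{Gap}(h,d)$
> **Input:** a graph $G$
> **Yes:** $G$ contains $K_h$
> **No:** every subgraph of $G$ on at most $h$ vertices has degeneracy at most $d$

Both can be solved in time $O(N^{d+2})$ by looking for $K_{d+2}$. Our main result is that increasing $h$ never makes them easy.

**Theorem 1.**
1. *If ETH holds, there is $\delta>0$ such that, for all sufficiently large $d$ and all $h\ge d+2$, $\mathrm{ColGap}(h,d)$ cannot be solved in time $O(N^{\delta d})$.*
2. *If Gap-ETH holds, there is $\delta>0$ such that, for all sufficiently large $d$ and all $h\ge d+2$, $\mathrm{Gap}(h,d)$ cannot be solved in time $O(N^{\delta d^{1/3}})$, even by a randomised algorithm.*

The constants hidden in $O(\cdot)$ may depend arbitrarily on $h$ and $d$. The second part gives a lower bound for each individual pattern.

**Theorem 2.** *Assume Gap-ETH. There is $\delta>0$ such that no graph $H$ of sufficiently large degeneracy $d$ can be detected in time $O(N^{\delta d^{1/3}})$. The same holds for every loop-free digraph whose underlying graph is $H$. Moreover:*
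1. *$\mathrm{Sub}(C)\notin\mathrm{FPT}$ for every class $C$ of unbounded degeneracy.*
2. *If $C$ has bounded clique-width, or its induced cycles have bounded length, then $\mathrm{Sub}(C)\in\mathrm{FPT}$ if and only if $C$ has bounded treewidth.*

For an example, take a bipartite graph of large girth and large minimum degree, and attach any further bipartite structure to it without creating short cycles. The result has a single edge as its core and contains no $K_{2,2}$. Thus neither the homomorphism dichotomy [15] nor the hardness of bicliques [7, 20] applies to it, but Theorem 2 does.

Theorem 1 also determines the fixed-parameter approximability of three basic problems.

**Theorem 3.** *Let $g$ be an unbounded function and $f$ any function. None of the following tasks can be performed in time $f(k)\cdot N^{O(1)}$.*
1. *(Under ETH.) Given a graph with a $k$-clique, find a clique with at least $g(k)$ vertices.*
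2. *(Under ETH.) Given a satisfiable instance with $k$ variables, total domain size $N$ and one constraint on each pair of variables, satisfy at least $k\,g(k)$ constraints.*
3. *(Under Gap-ETH.) Given a graph with a $k$-clique, find $k$ vertices that span at least $k\,g(k)$ edges.*

These thresholds are optimal: a single vertex, or a star with $k-1$ edges, can be found in polynomial time.

| Problem | Earlier hardness | This paper |
|---|---|---|
| $\mathrm{Sub}(C)$ | cores of unbounded treewidth [15], bicliques [7, 20], grids and walls [8] | all classes of unbounded degeneracy, Gap-ETH |
| Clique | ratio $k^{o(1)}$ if $\mathrm{FPT}\ne\mathrm{W}[1]$ [19]; ratio $o(k)$ under Gap-ETH [7] | ratio $o(k)$, ETH |
| Binary CSP | ratio $k^{1-o(1)}$ under Gap-ETH [11] | ratio $o(k)$, ETH |
| Densest $k$-Subgraph | ratio $k^{o(1)}$ under Gap-ETH [7]; ratio $o(k)$ under an average-case hypothesis [24] | ratio $o(k)$, Gap-ETH |

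Finally, we return to the parameterisation of [5]. A *canonical DAG* is a digraph in which every vertex is a source or a sink. Its *sink graph* has the vertices of positive indegree as its vertices, two being adjacent if they have a common in-neighbour. This is the primal graph of the contour defined in [5].

**Corollary 4.** *Assume Gap-ETH. Let $\vec C$ be a class of canonical DAGs of bounded outdegree whose sink graphs have unbounded degeneracy. Detecting patterns from $\vec C$ is not in FPT when parameterised by the size of the pattern plus the maximum outdegree of the host.*

## 3 Technical Overview

In both reductions a host vertex describes roughly a $1/K$ fraction of an assignment, and edges express consistency. A formula of size $m$ gives a host of size $2^{O(m/K)}$, and a satisfying assignment gives a clique. The task is to show that a dense subgraph yields a solution, with a density threshold that depends on $K$ but not on $h$.

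### 3.1 Colourful patterns

ETH provides no gap, and creating one with known constant-query PCPs increases the size by more than the constant factor we can afford. However, our host vertices can hold very large pieces of a proof. We arrange the formula in a cube so that every constraint lies in an axis-parallel slice, and encode both the assignment and the constraints with a code of constant rate. This gives $O(m^{1/3})$ planes of $O(m^{2/3})$ symbols each. If most pairs of planes agree, the formula is satisfiable.

Each colour is responsible for about a $1/K$ fraction of the planes. A dense colourful subgraph $J$ may have large girth and poor expansion, so agreement along its edges is not obviously useful. But the vertices of $J$ holding a given plane behave like a random subset, and they agree within each component of that subset. We show that some vertex of $J$ almost always has all its chosen neighbours in a single component. Its neighbourhood then supplies consistent values for most planes.

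### 3.2 Uncoloured patterns

Without colours, a dense subgraph could consist of many variations of one partial assignment. We avoid this by drawing the host vertices at random, with just enough of them for a satisfying assignment to give a large clique.

If the formula is far from satisfiable, then any $O(K^2)$ host vertices have an exponentially small chance of a further common neighbour. Every graph of large minimum degree has a small set of seeds such that far more vertices have many neighbours among the seeds. A union bound over the seeds excludes all such graphs at once.

### 3.3 Related Work and Outlook

Lin [21] and Karthik and Khot [19] proved inapproximability of Clique assuming $\mathrm{FPT}\neq\mathrm{W}[1]$. Guruswami et al. [17] derived constant-gap hardness of binary CSP from ETH, and Bafna, Karthik and Minzer [2] made the running-time bound nearly tight. An $N^{\Omega(d)}$ bound for detecting a prescribed colourful pattern of average degree $d$, without a gap, is due to Curticapean et al. [9]. The closest precedent for Theorem 1(2) is by Manurangsi, Rubinstein and Schramm [24], who obtain a gap of this kind, with a better exponent, from the average-case Strongish Planted Clique Hypothesis. These comparisons are to the best of our knowledge.

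Several ingredients are borrowed:

- Multiplication codes and their tensor products are used for proof systems by Meir [25], and for linear-length PCPs by Ben-Sasson et al. [3].
- Our analysis of the plane test follows Ben-Sasson and Sudan [4] and Viderman [27].
- Agreement tests for random subsets appear in [11].
- Counting merges of components is in the spirit of Burton and Keane [6], and of Villányi's random-order argument in rigidity theory [28].
- The graph of partial assignments, and its subsampling, come from [7, 12, 22].

We have not been able to prove Theorem 1(2) from ETH, or to raise its exponent to $\Omega(d)$. We make no claim about pattern classes of bounded degeneracy.

## 4 Preliminaries

### 4.1 Graphs

We write $[s]=\{1,\dots,s\}$. A graph has degeneracy at most $d$ if and only if it has no subgraph of minimum degree at least $d+1$. On $k$ vertices, such a graph has at most $dk$ edges and no $K_{d+2}$. A *$\tau$-random* subset contains each element independently with probability $\tau$.

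### 4.2 Complexity Assumptions

All clauses have at most three literals, on distinct variables. We use the following standard forms of the hypotheses.

**ETH.** There is $\delta_1>0$ such that satisfiability of formulas with $m$ clauses, each variable occurring in at most three of them, cannot be decided in time $O(2^{\delta_1m})$. This form follows from the usual one by sparsification [18] and splitting of variables.

**Gap-ETH** [10, 23]**.** There are $\delta_2,\varepsilon\in(0,1)$ and an integer $b$ for which no randomised algorithm solves the following problem in time $O(2^{\delta_2n})$. The input is a formula with $n$ variables, each occurring in at most $b$ clauses. The task is to distinguish satisfiable formulas from those in which every assignment falsifies at least $\varepsilon n$ clauses. The bound on occurrences follows from the linear-size reduction of [26].

### 4.3 Codes

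Let $\mathbb F$ be the field with $64^2$ elements. We use a theorem of Garcia and Stichtenoth [13]: for every $\ell=64^i$ with $i\ge1$, there is a function field over $\mathbb F$ of genus at most $\ell$ with at least $63\ell$ rational places.

**Lemma 5.** *Given $s$, one can compute in time $2^{O(s^2)}$ an integer $n$ with $s\le n=O(s)$ and subspaces $\mathcal A\subseteq\mathcal B\subseteq\mathbb F^n$ such that:*

- *(C1) restriction to the coordinates $[s]$ is a bijection $\mathcal A\to\mathbb F^s$;*
- *(C2) every pointwise product of between one and four words of $\mathcal A$ lies in $\mathcal B$;*
- *(C3) every nonzero word of $\mathcal B$ has at most $n/2$ zeros.*

*Proof.* Let $\ell$ be the least number $64^i\ge s$ with $i\geq1$, and put $n=24\ell$. Choose distinct rational places $P,P_1,\dots,P_n$ of the corresponding function field. Let $\mathcal B$ consist of the evaluations of $L(12\ell P)$ at $P_1,\dots,P_n$. A nonzero function in this space has at most $12\ell$ zeros, which gives (C3).

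The divisor $3\ell P-P_1-\dots-P_s$ has degree at least $2\ell$. By Riemann–Roch, evaluation at $P_1,\dots,P_s$ therefore maps $L(3\ell P)$ onto $\mathbb F^s$. Let $\mathcal A$ consist of the evaluations of a complement of its kernel. This gives (C1) and (C2). Exhaustive search finds a suitable pair of subspaces within the stated time. ∎

For subspaces $\mathcal C_1,\mathcal C_2,\mathcal C_3\subseteq\mathcal B$, the tensor product $\mathcal C_1\otimes\mathcal C_2\otimes\mathcal C_3$ consists of the arrays on $[n]^3$ whose lines in direction $r$ lie in $\mathcal C_r$, for each $r$. If $I_r\subseteq[n]$ and $|I_r|>n/2$, then restriction to $I_r$ is injective on $\mathcal C_r$ by (C3). Tensoring these maps gives the following, which also holds in two dimensions.

**Fact 6.** *Let $|I_1|,|I_2|,|I_3|>n/2$. An array on $I_1\times I_2\times I_3$ whose lines in each direction $r$ are restrictions of words of $\mathcal C_r$ extends uniquely to an element of $\mathcal C_1\otimes\mathcal C_2\otimes\mathcal C_3$.*

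## 5 Detecting Colourful Patterns

Fix a formula $\varphi$ with $m$ clauses, as in ETH.

### 5.1 Arranging a Formula in a Cube

For a three-dimensional array $X$, let $X[r,a]$ be the $s\times s$ array of those entries whose $r$-th coordinate is $a$ and whose other coordinates lie in $[s]$.

**Lemma 7.** *In polynomial time one can compute $s=O(m^{1/3})$ and polynomials $f_{r,a,e}$ over $\mathbb F$, for $r\in[3]$, $a\in[s]$ and $e\in[s]^2$, each of degree at most three in $s^2$ variables, such that $\varphi$ is satisfiable if and only if some $X\in\mathbb F^{[s]^3}$ satisfies*
$$f_{r,a,e}(X[r,a])=0\qquad\text{for all } r,a,e. \tag{1}$$

*Proof.* Let $s$ be least with $s\lfloor s^2/10\rfloor\ge m$. Split the clauses into $s$ groups of size at most $s^2/10$. A variable shares a group with at most $9s^2/10$ other variables. We can thus greedily give each variable a position in $[s]^2$ so that variables sharing a group have different positions. The cell $(a,i,j)$ represents the variable of position $(i,j)$ in group $a$, if there is one.

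For each clause of group $a$, impose $\prod_y(X_y-\beta_y)=0$. Here $y$ ranges over the cells representing its variables in that group, and $\beta_y\in\{0,1\}$ is the value making the corresponding literal true. These equations involve only $X[1,a]$.

The cells representing one variable share their second coordinate $i$. Link them by a chain of equalities, which involve only $X[2,i]$. Each slice receives at most $s^2$ equations, and we pad with zero polynomials.

A satisfying assignment gives a solution of (1). Conversely, a solution gives each variable a single value in $\mathbb F$, and makes some literal of every clause true. Values outside $\{0,1\}$ can be replaced arbitrarily. ∎

### 5.2 Encoding by Planes

Take $n,\mathcal A,\mathcal B$ from Lemma 5, and let $\mathcal B_0$ consist of the words of $\mathcal B$ that vanish on $[s]$. Using (C1) on each coefficient, extend the definition of $f_{r,a,e}$ to all $a\in[n]$, so that every coefficient, as a function of $a$, lies in $\mathcal A$. By (C2),
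$$X\in\mathcal A^{\otimes3}\quad\Longrightarrow\quad\bigl(f_{r,a,e}(X[r,a])\bigr)_{a\in[n]}\in\mathcal B. \tag{2}$$

We work with four arrays $X,W_1,W_2,W_3$ on $[n]^3$. The code prescribed for $X$ is $\mathcal A$ in every direction. The code prescribed for $W_r$ is $\mathcal B_0$ in direction $r$, and $\mathcal A$ in the other two directions.

The *plane* $(r,a)$ is the set of points of $[n]^3$ with $r$-th coordinate $a$. A *label* of this plane gives values to the four arrays on it, subject to two conditions. Every axis-parallel line in the plane must lie in its prescribed code, and
$$W_r[r,a](e)=f_{r,a,e}(X[r,a])\qquad\text{for all }e\in[s]^2. \tag{3}$$
A plane has at most $|\mathbb F|^{4n^2}$ labels.

Labels of two non-parallel planes are *compatible* if they agree on the common line. Given labels for some of the planes, a pair of non-parallel planes is *bad* unless both have labels and these are compatible. There are $3n^2$ non-parallel pairs.

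**Lemma 8.** *If $\varphi$ is satisfiable, there is a labelling with no bad pair. If there is a partial labelling with at most $n^2/40$ bad pairs, then $\varphi$ is satisfiable.*

*Proof.* For the first claim, extend a solution of (1) to $X\in\mathcal A^{\otimes3}$. Define $W_r$ by (3) for all $a\in[n]$. By (1) and (2), the resulting lines in direction $r$ lie in $\mathcal B_0$. Extend $W_r$ in the other two directions using (C1). Restricting the four arrays to the planes gives the labelling.

For the second claim, call a plane *heavy* if it belongs to at least $n/4$ bad pairs, and *light* otherwise. There are at most $n/5$ heavy planes, and they include all unlabelled ones.

Any two light non-parallel planes $x,y$ have compatible labels. Otherwise, by (C3), their labels differ at $n/2$ or more points of the common line. The plane in the third direction through any such point forms a bad pair with $x$ or with $y$. So one of $x,y$ would be heavy.

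Let $I_r$ index the light planes in direction $r$, so that $|I_r|\ge4n/5$. Their labels define four arrays on $I_1\times I_2\times I_3$. By Fact 6, these extend to arrays $X,W_1,W_2,W_3$ on $[n]^3$ with all lines in the prescribed codes. By the two-dimensional version, the extensions agree with the entire label of every light plane.

Fix $r$ and $e$. Equation (3) now holds for all $a\in I_r$. As functions of $a$, its left side lies in $\mathcal B_0$ and, by (2), its right side lies in $\mathcal B$. By (C3) they are equal. Hence the right side vanishes on $[s]$, which is (1). ∎

### 5.3 Agreement Along a Dense Graph

Let $v$ be a vertex of a graph $J$, with neighbourhood $U$. A set $O\subseteq V(J)\setminus\{v\}$ is *split at $v$* if at least two components of $J[O]$ meet $U$.

**Lemma 9.** *Let $J$ have minimum degree at least $D$, let $K\ge1$, and suppose $\eta=2K/D\le1$. There are a vertex $v$, with neighbourhood $U$, and a number $\tau\in[1/(2K),1/K]$ with the following property. If $O$ is a $\tau$-random subset of $V(J)\setminus\{v\}$, and $u\in U$ is uniform and independent of $O$, then*
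$$\Pr[O\cap U=\emptyset]\le\eta,\qquad \Pr[O\cup\{u\}\text{ is split at }v]\le\sqrt{2\eta}.$$

*Proof.* Let $\pi_v(\tau)$ be the probability that a $\tau$-random subset of $V(J)\setminus\{v\}$ is split at $v$. Give the vertices independent uniform times in $[0,1]$, and insert them in that order.

The number of components rises, by one, exactly when the inserted vertex precedes all its neighbours. For each vertex this has probability at most $1/(D+1)$. The number falls by at least one whenever the set of earlier vertices is split at the inserted vertex. It starts at zero and is never negative, so
$$\sum_v\int_0^1\pi_v(\tau)\,d\tau\le\frac{|V(J)|}{D+1}.$$
Hence there are $v$ and $\tau\in[1/(2K),1/K]$ with $\pi_v(\tau)\le\eta$.

We have $\tau|U|\ge1/\eta$, so $\Pr[O\cap U=\emptyset]\le e^{-1/\eta}\le\eta$. For the second bound, every set $S\subseteq V(J)\setminus\{v\}$ satisfies
$$\Pr[O\cup\{u\}=S]=\frac{|S\cap U|}{|U|}\Bigl(1+\frac{1-\tau}{\tau}\Bigr)\Pr[O=S]=\frac{|S\cap U|}{\tau|U|}\Pr[O=S].$$
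The random variable $|O\cap U|/(\tau|U|)$ has second moment at most $1+1/(\tau|U|)\le2$. By Cauchy–Schwarz, the probability that $O\cup\{u\}$ is split is at most $\sqrt{2\pi_v(\tau)}$. ∎

### 5.4 The Intractability Result

Fix integers $K\geq 2$ and $h$, and let $m$ be large enough that $n\ge K^h$. Choose a map $\sigma:[n]\to[K]^h$ that takes each value at most $2n/K^h$ times. Colour $i\in[h]$ *owns* the plane $(r,a)$ if $\sigma(a)_i=1$. Each colour owns at most $6n/K$ planes.

Define the host $G$ as follows. A vertex of colour $i$ labels all planes owned by $i$, with no incompatible pair. Two vertices of different colours are adjacent if both of these conditions hold:

- they give the same label to every plane they both own;
- each label of one is compatible with each label of the other on a non-parallel plane.

Since $n^3=O(m)$, there is an absolute constant $c$ such that
$$N\le h\,|\mathbb F|^{24n^3/K}\le h\,2^{cm/K}.$$
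For fixed $h$ and $K$, the host can be built in time $2^{2cm/K+o(m)}$. If $\varphi$ is satisfiable, then $G$ contains $K_h$ by Lemma 8.

**Lemma 10.** *If $G$ has a colourful subgraph $J$ of minimum degree at least $D=2\cdot10^6K$, then $\varphi$ is satisfiable.*

*Proof.* Take $v,U,\tau$ from Lemma 9, with $\eta=10^{-6}$. Perform the following experiment independently for each plane $x$. Among the vertices of $J-v$ whose colour owns $x$, keep each with probability $\tau K$, and call the resulting set $O_x$. If $O_x\cap U\ne\emptyset$, choose $u_x$ uniformly from it, and give $x$ the label assigned to it by $u_x$.

We claim that a non-parallel pair $x,y$ is not bad provided that
$$O_x\cap U\ne\emptyset,\qquad O_y\cap U\ne\emptyset,\qquad O_y\cup\{u_x\}\text{ is not split at }v. \tag{4}$$
Indeed, all vertices in one component of $J[O_y]$ give $y$ the same label. By (4), there is a path from $u_x$ to $u_y$ in $J[O_y\cup\{u_x\}]$.

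If $u_x\in O_y$, then $u_x$ itself assigns the chosen labels to both $x$ and $y$, so they are compatible. Otherwise, the second vertex $w$ of the path is connected to $u_y$ within $O_y$, and thus assigns the chosen label to $y$. The edge $u_xw$ then guarantees compatibility. This proves the claim.

Now choose two distinct directions $r,r'$ at random and independent uniform $a,a'\in[n]$. Put $x=(r,a)$ and $y=(r',a')$.

Suppose first that $\sigma(a)$ and $\sigma(a')$ were independent and uniform in $[K]^h$. Since $J$ is colourful, $O_x$ and $O_y$ would be independent $\tau$-random sets. Conditioned on its existence, $u_x$ would be uniform in $U$ and independent of $O_y$. By Lemma 9, (4) would fail with probability at most $2\eta+\sqrt{2\eta}$.

The actual distribution of $(\sigma(a),\sigma(a'))$ is pointwise at most four times the uniform one. The expected number of bad pairs is therefore at most
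$$3n^2\cdot4\bigl(2\eta+\sqrt{2\eta}\bigr)<n^2/40.$$
Some outcome attains this bound, and Lemma 8 applies. ∎

*Proof of Theorem 1(1).* Given large $d$, put $K=\lfloor d/(2\cdot10^6)\rfloor$, so that $d/K\le4\cdot10^6$. By Lemma 10, an unsatisfiable formula gives a No-instance of $\mathrm{ColGap}(h,d)$. A satisfiable one gives a Yes-instance.

An $O(N^{\delta d})$-time algorithm would thus decide satisfiability in time
$$2^{2cm/K+o(m)}+O\bigl(2^{4\cdot10^6c\delta m}\bigr).$$
For $\delta=\delta_1/(4\cdot10^6c)$ and $K>2c/\delta_1$, this contradicts ETH. Neither choice depends on $h$. ∎

## 6 Detecting Subgraphs

In this section $\varphi$ is a formula with $n$ variables, as in Gap-ETH. Call it *far* if every assignment falsifies at least $\varepsilon n$ clauses. Fix an integer $K\ge4$, and put $p=1/K$ and $q=p^2/(14b)$.

### 6.1 Random Sets of Literals

An *item* of a clause is an assignment to its variables that satisfies it, viewed as a set of literals. A clause $Z$ has $i_Z\le7$ items. Generate a random set $\alpha$ of literals by the following independent choices.

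- For each variable, include its positive literal, its negative literal, or neither, with probabilities $p$, $p$ and $1-2p$.
- For each item of each clause, add all its literals with probability $q$.

For a set $B$ of literals, put
$$\mu(B)=\Pr[\alpha\subseteq B],\qquad B^\perp=\{y:\neg y\notin B\}.$$
Let $k_0=\sum_Z(i_Z-1)\le6bn$ and $\rho=(1-p)^n(1-q)^{k_0}$. If $B$ is the set of true literals of a satisfying assignment, then $B^\perp=B$ and $\mu(B)=\rho$.

**Lemma 11.** *If $\varphi$ is far, then $\mu(B)\mu(B^\perp)\le\rho^2e^{-2\varepsilon qn}$ for every $B$.*

*Proof.* Let $j_x\in\{0,1,2\}$ be the number of literals of variable $x$ in $B$. Let $k(B)$ be the number of items, over all clauses, that are not contained in $B$. Then
$$\mu(B)=(1-q)^{k(B)}\prod_x(1-2p+j_xp).$$
The set $B^\perp$ contains $2-j_x$ literals of $x$, and contains the same literal as $B$ when $j_x=1$.

Let $z$ be the number of variables with $j_x\ne1$. In $\mu(B)\mu(B^\perp)$, each of them contributes $1-2p\le(1-p)^2(1-p^2)$. Every other variable contributes $(1-p)^2$.

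At most $bz$ clauses contain one of these $z$ variables, and each such clause contributes at least $0\ge(i_Z-1)-6$ to $k(B)$. On each remaining clause, $B$ is an assignment. That clause contributes $i_Z-1$ if it is satisfied and $i_Z$ if it is falsified. Since $\varphi$ is far, at least $\varepsilon n-bz$ of the remaining clauses are falsified. Therefore
$$k(B)\ge k_0+\varepsilon n-7bz,$$
and the same holds for $B^\perp$. Bernoulli's inequality gives $1-p^2\le(1-q)^{14b}$, so
$$\mu(B)\mu(B^\perp)\le\rho^2(1-p^2)^z(1-q)^{2\varepsilon n-14bz}\le\rho^2(1-q)^{2\varepsilon n}\le\rho^2e^{-2\varepsilon qn}.\qquad∎$$

### 6.2 Seeds in Dense Graphs

**Lemma 12.** *Let $t\ge8$ and $M\ge1$ be integers. Every graph $J$ of minimum degree at least $8Mt$ has a nonempty vertex set $S$ such that more than $M|S|$ vertices outside $S$ have at least $t$ neighbours in $S$.*

*Proof.* Let $S$ be $1/(4M)$-random. The number of neighbours that a given vertex has in $S$ is binomial with mean at least $2t\ge16$. By Chebyshev's inequality, it is at least $t$ with probability at least $3/4$. Independently, the vertex lies outside $S$ with probability at least $3/4$.

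If $R$ counts the vertices with both properties, then
$$\mathbb E\bigl[R-M|S|\bigr]\ge(9/16-1/4)\,|V(J)|>0.$$
Choose an outcome with $R>M|S|$. Since $R>0$, the set $S$ is nonempty. ∎

### 6.3 The Intractability Result

Put
$$\gamma=\varepsilon qn/3,\qquad N=\lceil e^\gamma/\rho\rceil,\qquad t=\lceil3n/\gamma\rceil,\qquad M=\lceil6pn/\gamma\rceil.$$
The numbers $t=\Theta(K^2)$ and $M=\Theta(K)$ do not depend on $n$, and $t\ge8$. For large $n$ we have $N\le e^{3pn}$, because $-\ln\rho\le2pn+12bqn$.

Draw $N$ independent copies $\alpha_1,\dots,\alpha_N$ of $\alpha$. The host $G$ has vertex set $[N]$, and distinct $i,j$ are adjacent if $\alpha_i\subseteq\alpha_j^\perp$. This relation is symmetric: it says that no literal of $\alpha_i$ has its negation in $\alpha_j$. We say that vertex $i$ *lies in* $B$ if $\alpha_i\subseteq B$.

**Lemma 13.** *Fix $K$ and $h$. Each of the following holds with probability $1-o(1)$ as $n\to\infty$.*
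1. *If $\varphi$ is satisfiable, then $G$ contains $K_h$.*
2. *If $\varphi$ is far, then $G$ has no subgraph on at most $h$ vertices with minimum degree at least $8Mt$.*

*Proof.* The vertices lying in a fixed satisfying assignment form a clique. Their number is binomial with mean $N\rho\ge e^\gamma\to\infty$. This proves the first claim.

Suppose that $\varphi$ is far. Call $B$ *rare* if $N\mu(B)\le e^{-\gamma}$. By Lemma 11, for large $n$,
$$N\mu(B)\cdot N\mu(B^\perp)\le4e^{2\gamma}e^{-6\gamma}\le e^{-2\gamma}.$$
Hence, for every $B$, at least one of $B$ and $B^\perp$ is rare. For a vertex set $T$, write $B_T=\bigcup_{i\in T}\alpha_i$. We exclude two events.

*Event 1: some $t$ vertices lie in a common rare set.* There are $4^n$ sets of literals, so this has probability at most $4^ne^{-\gamma t}\le(4/e^3)^n=o(1)$.

*Event 2: there are a set $S$ with $1\le|S|\le h$ and $M|S|$ vertices outside $S$, each lying in a rare set of the form $B_T^\perp$ with $T\subseteq S$ and $|T|=t$.* Fix $S$ and condition on $(\alpha_i)_{i\in S}$. This determines at most $h^t$ relevant rare sets. Each remaining vertex independently lies in one of them with probability at most $h^te^{-\gamma}/N$. Summing over $S$ and the $M|S|$ further vertices bounds the probability of Event 2 by
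$$\sum_{j=1}^h N^j\bigl(h^te^{-\gamma}\bigr)^{Mj}\le\sum_{j=1}^h\bigl(h^{tM}e^{-3pn}\bigr)^j=o(1).$$

Assume that neither event occurs, but that $G$ has a subgraph as in the second claim. Take $S$ from Lemma 12. Each of the more than $M|S|$ vertices given by that lemma is adjacent to all members of some $t$-set $T\subseteq S$, and so lies in $B_T^\perp$.

The $t$ vertices of $T$ lie in $B_T$. As Event 1 does not occur, $B_T$ is not rare, and therefore $B_T^\perp$ is rare. Thus Event 2 occurs, a contradiction. ∎

*Proof of Theorem 1(2).* Given large $d$, choose the largest $K$ with $8Mt\le d$. Then $K\ge c'd^{1/3}$, where $c'>0$ depends only on $b$ and $\varepsilon$. By Lemma 13, the construction is a randomised reduction to $\mathrm{Gap}(h,d)$ with error $o(1)$.

The reduction takes time $e^{6n/K}n^{O(1)}$, and an $O(N^{\delta d^{1/3}})$-time algorithm takes time $O(e^{3\delta n/c'})$ on its output. For small $\delta$ and large $d$, both chosen independently of $h$, this contradicts Gap-ETH. ∎

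## 7 Proofs of the Classifications

*Proof of Theorem 2.* Let $H$ have $h$ vertices and degeneracy $d$, so $h\ge d+1$. Every Yes-instance of $\mathrm{Gap}(h,d-1)$ contains $H$, and no No-instance does. Theorem 1(2) gives the lower bound, after decreasing $\delta$. For a digraph pattern, replace each host edge by two opposite arcs.

An algorithm for $\mathrm{Sub}(C)$ with running time $f(|H|)N^{c}$ detects each fixed $H\in C$ in time $O(N^c)$. It therefore exists only if $C$ has bounded degeneracy. This proves the first item.

For the second item, bounded treewidth implies tractability by colour-coding [1]. For the converse, it suffices to show that bounded degeneracy implies bounded treewidth in these classes. Graphs of bounded clique-width without a $K_{t,t}$ subgraph have bounded treewidth [16], and degeneracy below $t$ excludes $K_{t,t}$. Graphs of bounded degeneracy whose induced cycles have bounded length also have bounded treewidth [14]. ∎

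*Proof of Theorem 3.* Suppose that one of the tasks has an algorithm with running time $f(k)N^c$, where $c\geq 2$. Choose $d$ so that the exponent in the relevant part of Theorem 1 exceeds $c$. Then fix $k$ with $g(k)\ge d+2$. We may assume $k\ge d+2$, since otherwise the task is impossible on $K_k$.

For the first two tasks, take an instance of $\mathrm{ColGap}(k,d)$. In the second task the colour classes are the domains, and adjacency defines the constraints. For the third task, take an instance of $\mathrm{Gap}(k,d)$. Run the algorithm for its allotted time and check its output.

It succeeds on Yes-instances. On No-instances it cannot succeed: cliques have at most $d+1$ vertices, and every admissible set of $k$ vertices spans at most $dk$ edges. We have thus solved the gap problem in time $O(N^c)$, contradicting Theorem 1. ∎

*Proof of Corollary 4.* Let $a$ bound the outdegrees in $\vec C$. Let $\vec H\in\vec C$ have $h$ vertices and a sink graph of degeneracy $d$. Given an instance $G$ of $\mathrm{Gap}(h,d-1)$, build a digraph $\vec G$ as follows. Start with $V(G)$ and no arcs. For every nonempty clique $Q$ of $G$ with $|Q|\le a$, add $h$ new vertices with out-neighbourhood $Q$. The result has size $O(N^a)$ and maximum outdegree at most $a$.

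If $G$ contains $K_h$, map the sinks of $\vec H$ injectively into this clique, and map each remaining vertex to its own suitable new vertex. This gives a copy of $\vec H$. Conversely, a copy of $\vec H$ places the vertices of the sink graph in $V(G)$, and any two with a common in-neighbour are adjacent there. So $G$ contains the sink graph and is not a No-instance.

A fixed-parameter algorithm with exponent $c$ would therefore solve $\mathrm{Gap}(h,d-1)$ in time $O(N^{a\max(c,1)+2})$. Since $d$ can be arbitrarily large, this contradicts Theorem 1(2). ∎

## References

1. N. Alon, R. Yuster, U. Zwick. Color-coding. *J. ACM*, 1995.
2. M. Bafna, Karthik C. S., D. Minzer. Near optimal constant inapproximability under ETH for fundamental problems in parameterized complexity. *STOC*, 2025.
3. E. Ben-Sasson, Y. Kaplan, S. Kopparty, O. Meir, H. Stichtenoth. Constant rate PCPs for Circuit-SAT with sublinear query complexity. *J. ACM*, 2016.
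4. E. Ben-Sasson, M. Sudan. Robust locally testable codes and products of codes. *Random Struct. Algorithms*, 2006.
5. M. Bressan, M. Lanzinger, M. Roth. The complexity of pattern counting in directed graphs, parameterised by the outdegree. *STOC*, 2023. arXiv:2211.01905.
6. R. Burton, M. Keane. Density and uniqueness in percolation. *Comm. Math. Phys.*, 1989.
7. P. Chalermsook, M. Cygan, G. Kortsarz, B. Laekhanukit, P. Manurangsi, D. Nanongkai, L. Trevisan. From Gap-ETH to FPT-inapproximability: Clique, Dominating Set, and more. *FOCS*, 2017.
8. Y. Chen, M. Grohe, B. Lin. The hardness of embedding grids and walls. *WG*, 2017. arXiv:1703.06423.
9. R. Curticapean, S. Döring, D. Neuen, J. Wang. Can you link up with treewidth? *STACS*, 2025.
10. I. Dinur. Mildly exponential reduction from gap 3SAT to polynomial-gap label-cover. ECCC TR16-128, 2016.
11.	I. Dinur, P. Manurangsi. ETH-hardness of approximating 2-CSPs and Directed Steiner Network. *ITCS*, 2018.
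12. U. Feige, S. Kogan. Hardness of approximation of the balanced complete bipartite subgraph problem. Technical report, Weizmann Institute, 2004.
13. A. Garcia, H. Stichtenoth. On the asymptotic behaviour of some towers of function fields over finite fields. *J. Number Theory*, 1996.
14. P. Gartland, D. Lokshtanov, M. Pilipczuk, M. Pilipczuk, P. Rzążewski. Finding large induced sparse subgraphs in $C_{>t}$-free graphs in quasipolynomial time. *STOC*, 2021. arXiv:2007.11402, Theorem 3.
15. M. Grohe. The complexity of homomorphism and constraint satisfaction problems seen from the other side. *J. ACM*, 2007.
16. F. Gurski, E. Wanke. The tree-width of clique-width bounded graphs without $K_{n,n}$. *WG*, 2000.
17. V. Guruswami, B. Lin, X. Ren, Y. Sun, K. Wu. Parameterized inapproximability hypothesis under Exponential Time Hypothesis. *STOC*, 2024.
18. R. Impagliazzo, R. Paturi, F. Zane. Which problems have strongly exponential complexity? *J. Comput. Syst. Sci.*, 2001.
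19. Karthik C. S., S. Khot. Almost polynomial factor inapproximability for parameterized $k$-Clique. *CCC*, 2022.
20. B. Lin. The parameterized complexity of the $k$-Biclique problem. *J. ACM*, 2018.
21. B. Lin. Constant approximating $k$-Clique is W[1]-hard. *STOC*, 2021.
22. P. Manurangsi. Almost-polynomial ratio ETH-hardness of approximating Densest $k$-Subgraph. *STOC*, 2017.
23. P. Manurangsi, P. Raghavendra. A birthday repetition theorem and complexity of approximating dense CSPs. *ICALP*, 2017.
24. P. Manurangsi, A. Rubinstein, T. Schramm. The Strongish Planted Clique Hypothesis and its consequences. *ITCS*, 2021.
25. O. Meir. IP = PSPACE using error-correcting codes. *SIAM J. Comput.*, 2013.
26. C. Papadimitriou, M. Yannakakis. Optimization, approximation, and complexity classes. *J. Comput. Syst. Sci.*, 1991.
27. M. Viderman. A combination of testability and decodability by tensor products. *Random Struct. Algorithms*, 2015.
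28. S. Villányi. Every $d(d+1)$-connected graph is globally rigid in $\mathbb R^d$. *J. Combin. Theory Ser. B*, 2025.
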